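\documentclass[a4paper]{amsart}
\usepackage{amsmath, amsthm, amsfonts, mathtools, amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\title[Asymptotic dimension of $\mathrm{CAT}(0)$ $2$-complexes]{Asymptotic dimension of two-dimensional $\mathrm{CAT}(0)$ complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{setup}[defn]{Setup}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}

\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\IN}{\mathbb{N}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\CAT}{\mathrm{CAT}}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\spine}{sp}
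\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}

\begin{abstract}
Let~$X$ be a two-dimensional piecewise Euclidean $\CAT(0)$ complex of bounded geometry.
We prove that the asymptotic dimension of~$X$ is at most~$2$.
In particular, groups acting geometrically on such complexes have finite asymptotic dimension, which answers a question of Blufstein--Chepoi--Gui--Osajda.
The main step is a combination theorem that turns nested families of subtrees of a graph into covers of bounded multiplicity.
As applications, we show that these groups are exact, and we bound the asymptotic dimension of groups acting on~$X$ in terms of a vertex stabiliser.
\end{abstract}

\maketitle

\section{Introduction}
The large-scale geometry of a group can be studied through covers of the spaces on which it acts.
We call a subset of a metric space \emph{$r$-small} if its diameter is at most~$r$.
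The \emph{asymptotic dimension~$\asdim(Y)$} of a metric space~$Y$ is the infimum of~$n\in\IN$ such that, for every~$r>0$, there is a partition of~$Y$ into uniformly bounded sets, at most $n+1$ of which meet any given $r$-small set~\cite{Gro93,BD08}.
If a group~$G$ acts geometrically (that is, properly, cocompactly, and by isometries) on a proper geodesic space~$X$, then $\asdim(G)=\asdim(X)$.
The model result in non-positive curvature is due to Wright.

\begin{thm}[{\cite{Wri12}}]
\label{thm:Wright}
Let~$X$ be a finite dimensional $\CAT(0)$ cube complex.
Then
\[
\asdim(X)\le\dim(X).
\]
\end{thm}

The proof of Theorem~\ref{thm:Wright} rests on hyperplanes, which are not available for other shapes of cells.

\subsection*{Non-positively curved complexes}
It is a long-standing open problem whether all $\CAT(0)$ groups have finite asymptotic dimension.
Besides cube complexes, finiteness is known, for example, for hyperbolic groups~\cite{Gro93,Roe05}, for buildings~\cite{DS09}, and for proper $\CAT(0)$ spaces homeomorphic to the plane~\cite{CH10}.
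Hoda and Osajda established the weaker property~A for two-dimensional systolic complexes~\cite{HO18}.
Recently, Blufstein, Chepoi, Gui, and Osajda studied the Assouad--Nagata dimension of systolic complexes with almost flat intervals.
They ask whether groups acting geometrically on two-dimensional $\CAT(0)$ complexes have finite asymptotic dimension~\cite[Question~5.1]{BCGO26}.

\begin{defn}
A \emph{$\CAT(0)$ triangle complex} is a connected simplicial complex of dimension at most~$2$, built from Euclidean simplices of finitely many isometry types, whose length metric is~$\CAT(0)$.
It has \emph{bounded geometry} if the number of simplices containing a vertex is uniformly bounded.
\end{defn}

There is no condition on the angles of the triangles.
After subdivision, the definition covers every two-dimensional piecewise Euclidean $\CAT(0)$ complex with a cellular geometric group action.

\subsection*{Dimension estimates}
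We answer the above question in the affirmative, with the optimal bound.

\begin{thm}
\label{thm:main}
Let~$X$ be a $\CAT(0)$ triangle complex of bounded geometry.
Then
\[
\asdim(X)\le 2.
\]
\end{thm}

The strategy resembles that of the combination theorems of Capovilla, Li, and L\"oh for open covers with constraints on fundamental groups~\cite{CLL25}.
They trade covers for maps to complexes of small dimension and glue such maps in two ways~\cite[Lemma~2.4]{CLL25}.
Joining the targets adds the multiplicities of the covers, whereas using a piece of the space as its own target brings in the geometric dimension of that piece.
Both operations have metric analogues in our proof.

Finiteness is obtained from an additive estimate.
For this we need partial maps that can be combined, and their construction is the main new point.
We project balls radially to a distant sphere, which is a graph.
The images are trees, and the direction towards the centre of the sphere distinguishes at most one edge at each branch point.
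Because only finitely many angles occur in~$X$, these edges are consistent with each other (Proposition~\ref{prop:tame}).
Nested families of such trees yield covers of multiplicity at most~$20$ (Theorem~\ref{thm:combination}), and hence $\asdim(X)\le39$.
In a second step we compress the resulting nerves to the dimension of~$X$ itself (Proposition~\ref{prop:reduction}).

Our covers do not have linear control, so the version of the question for Assouad--Nagata dimension remains open.
We also make no claim about complexes of dimension at least~$3$.

\subsection*{Applications}
Theorem~\ref{thm:main} determines the asymptotic dimension of the corresponding groups.

\begin{cor}
\label{cor:groups}
Let~$G$ be a group acting simplicially and geometrically on a $\CAT(0)$ triangle complex.
Then the following hold:
\begin{enumerate}
\item Either~$G$ is virtually free or $\asdim(G)=2$;
\item The group~$G$ has property~A. In particular, $G$ is exact and embeds coarsely into a Hilbert space.
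\end{enumerate}
\end{cor}

We also obtain a combination theorem for actions with infinite stabilisers (Corollary~\ref{cor:stabilisers}).

\section{Combination of covers via trees}
We prove a combination theorem for nested families of subtrees of a graph (Theorem~\ref{thm:combination}).
This section is purely combinatorial.
We first rephrase asymptotic dimension in terms of maps.

\begin{defn}
Let~$Y$ be a metric space and let~$r>0$.
The \emph{$r$-multiplicity} of a map defined on~$Y$ is the supremum of the number of values that it takes on an $r$-small set.
If~$Y$ is a subspace of~$X$, the \emph{displacement} of a map $\lambda\colon Y\to X$ is $\sup_{y\in Y}d(y,\lambda(y))$.
\end{defn}

In other words, a map has $r$-multiplicity at most~$n+1$ if the images of the $r$-small sets span a simplicial complex of dimension at most~$n$.
Part~(i) of the following lemma is obtained by passing between a partition and a choice of one point in each member.
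Part~(ii) corresponds to taking the join of two such complexes, as in~\cite[Lemma~2.4~(ii)]{CLL25}.

\begin{lem}
\label{lem:basic}
Let~$Y$ be a metric space.
\begin{enumerate}
\item We have $\asdim(Y)\le n$ if and only if, for every~$r>0$, there is a map $Y\to Y$ of finite displacement and of $r$-multiplicity at most~$n+1$;
\item If $Y=Y_0\sqcup Y_1$, then the $r$-multiplicity of a map on~$Y$ is at most the sum of the $r$-multiplicities of its restrictions to~$Y_0$ and~$Y_1$. \qed
\end{enumerate}
\end{lem}

Graphs are finite, have no loops, and may have multiple edges. All edges have length~$1$.
A \emph{subtree} of a graph is a non-empty compact connected subspace that contains no circle; it need not be a union of edges.
Subtrees carry their intrinsic metric.
A \emph{germ} at a vertex is an edge issuing from that vertex, and a subtree \emph{contains} the germ if it contains a non-degenerate initial segment of the edge.
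A \emph{branch point} of a subtree is a vertex at which the subtree contains at least three germs.
A subtree without branch points is an \emph{arc}; we allow single points.
Oriented arcs are identified with intervals in~$\IR$ by arc length.

\begin{defn}
A \emph{track with $N$ steps} is an oriented arc together with points $e_0\le e_1\le\dots\le e_N$ on it, of which $e_0$ and~$e_N$ are its ends.
A set of tracks with $N$ steps is \emph{$\Lambda$-coherent} if all of them lie in one oriented arc, in whose coordinate any two (possibly equal) tracks $(e_j)_j$, $(e'_j)_j$ of the set satisfy
\[
|e_0-e'_0|\le\Lambda
\qquad\text{and}\qquad
e_j\le e'_{j+1}\quad\text{for all } j<N.
\]
\end{defn}

We label long tracks by markers and short tracks by averages.
The markers come from the standard greedy construction of a maximal separated set from a colouring, familiar from local algorithms~\cite{Lin92}.
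Averaging over nested families of sets is a common device in proofs of property~A~\cite{SW17,HO18}.

\begin{lem}
\label{lem:tracks}
For all $v,\Lambda\in\IN_{\ge1}$ there exists $N=N(v,\Lambda)\in\IN$ with the following property.
In every graph of valence at most~$v$, one can label each track with $N$ steps by a vertex, lying on the track or on an edge that meets the track, such that every $\Lambda$-coherent set of tracks receives at most five labels.
\end{lem}
\begin{proof}
We colour the vertices with colours $1,\dots,c$ such that distinct vertices at distance at most~$\Lambda$ have distinct colours.
Here~$c$ depends only on~$v$ and~$\Lambda$.
Set
\[
L\coloneqq(c+1)\Lambda+1,\qquad N\coloneqq 2L+\Lambda.
\]

Given an arc~$I$, we mark some of its vertices in $c$ rounds.
In round~$i$, we mark all vertices of colour~$i$ that have no previously marked vertex within distance~$\Lambda$ along~$I$.
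Along~$I$, marked vertices are then at least $\Lambda+1$ apart, and every vertex is within distance~$\Lambda$ of a marked one.
By induction on~$i$, whether a vertex of colour~$i$ is marked depends only on the part of~$I$ within distance $(i-1)\Lambda$ of it.
Hence, for arcs $I\subset I'$, the two markings agree at all vertices of~$I$ that have distance at least~$c\Lambda$ from both ends of~$I$.

We label a track of length at least~$2L$ by one of its marked vertices within distance $\Lambda+1/2$ of the point~$e_0+L$.
For a $\Lambda$-coherent set, these labels are marked vertices of the common arc, and they lie in an interval of length~$3\Lambda+1$.
So there are at most three of them.

We label a track of length less than~$2L$ by the vertex nearest to the point $\bar e\coloneqq(e_0+\dots+e_N)/(N+1)$, making a fixed choice at midpoints of edges.
Two such tracks in a $\Lambda$-coherent set satisfy
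\[
(N+1)(\bar e-\bar e')=e_N-e'_0+\sum_{j<N}(e_j-e'_{j+1})\le 2L+\Lambda=N.
\]
Therefore all points~$\bar e$ lie in an arc of length less than~$1$.
This arc contains at most one midpoint of an edge, so at most two labels occur.
\end{proof}

To extract tracks from trees, we need a preferred direction at the branch points.

\begin{defn}
A \emph{graph with gates} is a graph in which at most one germ at each vertex is declared to be \emph{inner}.
All other germs are \emph{outer}.
A subtree~$\tau$ is \emph{tame} if, for all distinct branch points $m,m'$ of~$\tau$, the arc $[m,m']\subset\tau$ contains an inner germ at~$m$ or at~$m'$.

For a branch point~$m$ of~$\tau$, let $H_m(\tau)$ be the subtree consisting of~$m$ and all~$p\in\tau$ such that $[m,p]$ contains an inner germ at~$m$.
The \emph{spine~$\spine(\tau)$} is the intersection of all~$H_m(\tau)$.
If~$\tau$ is an arc, we set $\spine(\tau)\coloneqq\tau$.
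\end{defn}

Subtrees of tame trees are tame.

\begin{lem}
\label{lem:spine}
Let~$\tau$ be a tame subtree of a graph with gates.
Then $\spine(\tau)$ is an arc, and in particular non-empty.
For~$p\in\tau$, let $e(p,\tau)$ be the point of~$\spine(\tau)$ nearest to~$p$ in~$\tau$.
Then the following hold:
\begin{enumerate}
\item\label{item:end} If~$p$ is a branch point of~$\tau$, then $e(p,\tau)$ is an end of~$\spine(\tau)$;
\item\label{item:monotone} If $\tau'\supset\tau$ is a tame subtree, then
\[
e(p,\tau)\in\bigl[p,e(p,\tau')\bigr]
\qquad\text{and}\qquad
e\bigl(e(p,\tau),\tau'\bigr)=e(p,\tau').
\]
\end{enumerate}
\end{lem}
\begin{proof}
By tameness, the subtrees~$H_m(\tau)$ intersect pairwise.
By the Helly property of trees, $\spine(\tau)$ is a non-empty subtree.
It contains at most one germ at each branch point of~$\tau$.
Thus it is an arc whose interior contains no branch point of~$\tau$.

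(i) If $p\in\spine(\tau)$, the claim has just been shown.
Otherwise, if $e(p,\tau)$ were an interior point of the spine, then the arc coming from~$p$ would make it a branch point of~$\tau$.

(ii) Let~$q$ be the point of~$\tau$ nearest to $p'\coloneqq e(p,\tau')$ in~$\tau'$.
Every branch point~$m$ of~$\tau$ is a branch point of~$\tau'$, and $q\in[m,p']\subset H_m(\tau')$.
Hence $q\in H_m(\tau)$ for all~$m$, that is, $q\in\spine(\tau)$.
It follows that $e(p,\tau)\in[p,q]\subset[p,p']$.
The second claim holds because $[p,p']$ meets $\spine(\tau')$ only in~$p'$.
\end{proof}

The following is the combination theorem.
It is essential that~$K$ does not depend on the graph.

\begin{thm}
\label{thm:combination}
For every $v\in\IN_{\ge1}$ and every function $\nu\colon\IN\to\IN_{\ge1}$ there exists~$K\in\IN$ with the following property.
Let~$Y$ be a metric space, let~$r>0$, and let~$\Gamma$ be a graph with gates of valence at most~$v$.
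For $y\in Y$ and $k\in\{0,\dots,K\}$, let $\tau(y,k)$ be a tame subtree of~$\Gamma$.
Suppose that the following hold:
\begin{enumerate}
\item\label{item:nested} $\tau(y,k)\subset\tau(y',k+1)$ whenever $d(y,y')\le r$ and~$k<K$;
\item The diameter of $\tau(y,k)$ is at most~$\nu(k)$.
\end{enumerate}
Then there is a map~$\lambda$ from~$Y$ to the vertices of~$\Gamma$ of $r$-multiplicity at most~$20$ such that each~$\lambda(y)$ lies on $\tau(y,K)$ or on an edge that meets~$\tau(y,K)$.
\end{thm}
\begin{proof}
Using Lemma~\ref{lem:tracks}, we set
\begin{align*}
N_0&\coloneqq N\bigl(v,\nu(1)\bigr), & k_0&\coloneqq N_0+1,\\
N_1&\coloneqq N\bigl(v,\nu(k_0+3)\bigr), & K&\coloneqq k_0+N_1+3.
\end{align*}
Let~$Y_0$ be the set of~$y\in Y$ for which $\tau(y,k_0)$ is an arc, and let $Y_1\coloneqq Y\setminus Y_0$.
We assign a track in~$\tau(y,K)$ to every~$y$, such that each $r$-small subset of~$Y_0$ or of~$Y_1$ splits into two parts with coherent tracks.
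We then let~$\lambda(y)$ be the label of this track.
By Lemma~\ref{lem:tracks} and Lemma~\ref{lem:basic}, the $r$-multiplicity of~$\lambda$ is at most $2\cdot2\cdot5$.

Let~$y\in Y_0$.
We choose an orientation of~$\tau(y,k_0)$ and let $e_j(y)$ be the maximum of the subarc~$\tau(y,j)$, for $0\le j\le N_0$.
Let $E\subset Y_0$ be $r$-small and fix~$y_*\in E$.
By~\ref{item:nested}, the arc $I\coloneqq\tau(y_*,k_0)$ contains $\tau(y,N_0)$ for all~$y\in E$.
We split~$E$ according to whether the orientation of $\tau(y,N_0)$ agrees with that of~$I$ or with the opposite one (arbitrarily if $\tau(y,N_0)$ is a point).
In each part, for the corresponding orientation of~$I$, we have $e_j(y)\le e_{j+1}(y')$ by~\ref{item:nested}.
Moreover, all~$e_0(y)$ lie in~$\tau(y_*,1)$.
So the tracks of each part are $\nu(1)$-coherent.

Let~$y\in Y_1$.
We choose a branch point~$m(y)$ of $\tau(y,k_0)$ and set
\[
e_j(y)\coloneqq e\bigl(m(y),\tau(y,k_0+2+j)\bigr)\qquad\text{for } 0\le j\le N_1.
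\]
These points form a track by Lemma~\ref{lem:spine}~\ref{item:monotone}.
Let $E\subset Y_1$ be $r$-small and fix~$y_*\in E$.
For all~$y\in E$ and all~$j$, we have
\[
\tau(y,k_0)\subset\tau_-\coloneqq\tau(y_*,k_0+1)\subset\tau(y,k_0+2+j)\subset\tau_+\coloneqq\tau(y_*,K).
\]
By Lemma~\ref{lem:spine}~\ref{item:end}, the point $e(m(y),\tau_-)$ is an end of~$\spine(\tau_-)$.
We split~$E$ accordingly.
On the part belonging to the end~$p$, Lemma~\ref{lem:spine}~\ref{item:monotone} gives
\[
e_j(y)=e\bigl(p,\tau(y,k_0+2+j)\bigr).
\]
By the same lemma, for $\tau_-\subset\tau\subset\tau_+$ the point $e(p,\tau)$ lies on the arc $[p,e(p,\tau_+)]$ and depends monotonically on~$\tau$.
Hence $e_j(y)\le e_{j+1}(y')$ on this arc, again by~\ref{item:nested}.
Finally, all~$e_0(y)$ lie in~$\tau(y_*,k_0+3)$.
So the tracks of each part are $\nu(k_0+3)$-coherent.
\end{proof}

\section{Spheres in triangle complexes}
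We prove that $\CAT(0)$ triangle complexes of bounded geometry have finite asymptotic dimension by applying Theorem~\ref{thm:combination} to metric spheres.
We use standard facts on $\CAT(0)$ spaces~\cite[Chapters~I.7 and~II.1--II.3]{BH99}: the metric is convex, local geodesics are geodesics, and nearest point projections onto closed convex sets are $1$-Lipschitz.
In particular, the triangles are convex and isometrically embedded.

\begin{setup}
\label{setup:sphere}
Let~$X$ be a $\CAT(0)$ triangle complex of bounded geometry.
\begin{itemize}
\item Let~$o$ be a vertex of~$X$ and let $b\coloneqq d(o,\cdot)$.
For~$p\ne o$, let~$\xi_p$ be the direction at~$p$ of the geodesic~$[p,o]$.
\item Let~$R>0$ be \emph{regular}, i.e., neither the value of~$b$ at a vertex nor the minimum of~$b$ on an edge.
The non-regular values form a discrete set.
\item Let $\Gamma\coloneqq b^{-1}(R)$.
Let $f\colon b^{-1}([R,\infty))\to\Gamma$ send~$y$ to the point of~$[o,y]$ at distance~$R$ from~$o$.
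This is a nearest point projection onto a ball, so it is $1$-Lipschitz.
\end{itemize}
\end{setup}

By the first variation formula~\cite[Corollary~II.3.6]{BH99}, the derivative of~$b$ at~$p$ in a direction~$w$ is
\begin{equation}
\label{eqn:variation}
-\cos\angle(\xi_p,w).
\end{equation}

We describe~$\Gamma$ as a graph.
Since~$b^2$ is strictly convex along geodesics, $\Gamma$ contains no non-degenerate geodesic segment.
Each edge of~$X$ meets~$\Gamma$ in at most two points.
These are interior points of the edge, and $b-R$ changes sign there.
Let~$\Delta$ be a triangle that meets~$\Gamma$.
The minimum of~$b$ on~$\Delta$ is attained on~$\partial\Delta$, so it is less than~$R$.
Thus $\Delta\cap b^{-1}([0,R])$ is a convex body that meets~$\partial\Delta$.
The part of its boundary in the interior of~$\Delta$ has closure~$\Gamma\cap\Delta$.
Therefore $\Gamma\cap\Delta$ consists of at most three disjoint convex curves, whose ends are the points of~$\Gamma\cap\partial\Delta$.

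We take these curves as the edges of~$\Gamma$, and the points of~$\Gamma$ on edges of~$X$ as its vertices.
At a vertex~$m$ of~$\Gamma$ there is one germ for each triangle containing~$m$.
Hence the valence of~$\Gamma$ is bounded independently of~$R$.
So is, for every~$a$, the number of edges of~$\Gamma$ that meet a ball of radius~$a$ in~$X$.

\begin{defn}
Let~$m$ be a vertex of~$\Gamma$.
Let~$u_m$ be the direction at~$m$, along the edge of~$X$ containing~$m$, in which~$b$ decreases.
We set $\beta(m)\coloneqq\angle(u_m,\xi_m)$.
By regularity, $\beta(m)<\pi/2$.
If $\beta(m)>0$, then~$\xi_m$ points into a unique triangle, and we declare the germ in this triangle to be inner.
If $\beta(m)=0$, all germs at~$m$ are outer.
\end{defn}

In this way~$\Gamma$ is a graph with gates.
By~\eqref{eqn:variation}, the tangent directions of~$\Gamma$ at any point~$p$ are the directions that form an angle of~$\pi/2$ with~$\xi_p$.
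In particular, the edges of~$\Gamma$ are convex $C^1$-curves.
At a vertex~$m$, the angle between a germ and~$u_m$ is
\begin{equation}
\label{eqn:germ}
\begin{cases}
\pi/2+\beta(m)&\text{if the germ is inner;}\\
\pi/2-\beta(m)&\text{if the germ is outer.}
\end{cases}
\end{equation}

The graph~$\Gamma$ may contain many short circles, as it does in a product of two trees.
However, the image of a distant ball contains none.

\begin{lem}
\label{lem:image}
In the situation of Setup~\ref{setup:sphere}, let $T>2a>0$ and let~$B$ be a closed ball of radius~$a$ on which $b\ge R+T$.
Set $\tau\coloneqq f(B)$ and $\eta\coloneqq\arcsin(2a/T)$.
Then the following hold:
\begin{enumerate}
\item\label{item:tree} $\tau$ is a subtree of~$\Gamma$;
\item\label{item:angle} $\cos\angle_p(o,q)\le\sin\eta$ for all distinct $p,q\in\tau$;
\item\label{item:turn} The tangent of an edge of~$\Gamma$ that is contained in~$\tau$ turns by a total angle in~$(0,2\eta]$;
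\item\label{item:crease} If~$\tau$ contains two outer germs at a vertex~$m$, then $\beta(m)\le\eta$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Since~$B$ is convex, $f|_B$ lifts to a map~$\widetilde f$ into the universal covering of a component of~$\Gamma$.
We show that $f(y)=f(y')$ implies $\widetilde f(y)=\widetilde f(y')$.
Then the compact tree~$\widetilde f(B)$ projects homeomorphically onto~$\tau$.

Let $p\coloneqq f(y)=f(y')$.
For $w\in[y,y']$ and $s\in[0,1]$, let~$w_s$ be the point of~$[p,w]$ at distance $s\cdot d(p,w)$ from~$p$.
By convexity, $d(w_s,y_s)\le2as$.
Since $p\in[o,y]$, we have $b(y_s)\ge R+sT$.
Thus $b(w_s)\ge R$, and the map $(w,s)\mapsto f(w_s)$ is defined.
It is a null-homotopy of the loop $f|_{[y,y']}$ relative to its ends, as required.

(ii) Let $p=f(y)$ and $q=f(y')$ with $y,y'\in B$.
Let $\gamma,\gamma'$ be the unit speed geodesics from~$o$ to~$y,y'$.
The function $g(t)\coloneqq d(\gamma(t),\gamma'(t))$ is convex on~$[0,R+T]$.
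Projecting to the ball of radius~$R+T$ shows that $g(R+T)\le2a$.
Hence the left derivative of~$g$ at~$R$ is at most~$2a/T$.
Let~$z$ be the midpoint of~$[p,q]$.
The first variation formula gives, as $t\searrow0$,
\begin{align*}
g(R-t)&\le d\bigl(\gamma(R-t),z\bigr)+d\bigl(z,\gamma'(R-t)\bigr)\\
&=g(R)-t\cdot\bigl(\cos\angle_p(o,q)+\cos\angle_q(o,p)\bigr)+o(t).
\end{align*}
So the sum of the two cosines is at most~$2a/T$.
Both are non-negative by~\eqref{eqn:variation}, because $b\le R$ on~$[p,q]$.

(iii) Let $p\ne q$ be interior points of the edge.
Let~$\delta$ be the angle at~$p$ between the chord~$[p,q]$ and the part of the edge from~$p$ to~$q$.
Since~$\xi_p$ is the inward normal, (ii) says that $\sin\delta\le\sin\eta$.
The angle~$\delta$ depends continuously on~$q$ and tends to~$0$ as~$q\to p$.
Therefore $\delta\le\eta$.
The same holds at~$q$, and the tangent turns between~$p$ and~$q$ by the sum of these two angles.
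The total angle is positive because the edge is not a segment.

(iv) Near~$m$, the two triangles containing the germs form a flat convex disc.
Choose points $p,q\in\tau$ on the two germs at the same distance from~$m$, and let this distance tend to~$0$.
By~\eqref{eqn:germ}, the chord~$[p,q]$ becomes perpendicular to~$u_m$, and its angle with the tangent line of~$\Gamma$ at~$p$ tends to~$\beta(m)$.
Thus $\cos\angle_p(o,q)\to\sin\beta(m)$, and the claim follows from~(ii).
\end{proof}

The next proposition is the geometric core of the proof.
By Lemma~\ref{lem:image}, the edges of~$X$ through two branch points of~$\tau$ are almost parallel.
As there are only finitely many shapes, they must be exactly parallel, and this forces tameness.

\begin{prop}
\label{prop:tame}
In the situation of Setup~\ref{setup:sphere}, for every~$a>0$ there exists~$T>0$, depending only on~$X$ and~$a$, with the following property.
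If~$B$ is a closed ball of radius~$a$ on which $b\ge R+T$, then $f(B)$ is a tame subtree of~$\Gamma$.
\end{prop}
\begin{proof}
Let~$\ell\ge1$ be a bound, independent of~$R$, for the number of edges of~$\Gamma$ that meet a ball of radius~$a$.
Let $A\subset\IR$ be the set of all numbers
\[
j\pi\pm\theta_1\pm\dots\pm\theta_n,
\]
where $j\in\IZ$, $0\le n\le\ell$, and the~$\theta_i$ are angles of triangles of~$X$.
This is a finite union of cosets of~$\pi\IZ$, so it has a least positive element~$\theta$.
We choose $T>2a$ such that $\eta\coloneqq\arcsin(2a/T)$ satisfies $4\ell\eta<\theta$.

Assume that the subtree $\tau\coloneqq f(B)$ is not tame.
Then there are distinct branch points $m,m'$ such that the germs of the arc $[m,m']\subset\tau$ at both ends are outer.
Since~$\tau$ lies in a ball of radius~$a$, this arc consists of $n\le\ell$ edges of~$\Gamma$.
At a branch point, $\tau$ contains two outer germs.
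Hence $\beta(m),\beta(m')\le\eta$ by Lemma~\ref{lem:image}~\ref{item:crease}.

Consecutive edges of the arc lie in distinct triangles, which share the edge of~$X$ through their common vertex.
We unfold copies of these $n$ triangles successively into the Euclidean plane, placing consecutive triangles on opposite sides of the shared edge.
At both ends of an edge of~$\Gamma$, the directions~$u$ point to the side on which~$b<R$.
So this side is the same along the whole unfolded curve from~$m$ to~$m'$, say the left.

Along each edge the curve turns left by an angle in~$(0,2\eta]$, by Lemma~\ref{lem:image}~\ref{item:turn}.
Let~$p$ be an interior vertex of the arc.
If one of its two germs at~$p$ is inner, then the curve has no corner at~$p$ by~\eqref{eqn:germ}.
If both are outer, it turns left by~$2\beta(p)$, which is at most~$2\eta$ by Lemma~\ref{lem:image}~\ref{item:crease}.
Thus the total turning angle~$\Theta$ satisfies
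\[
0<\Theta\le2\eta\cdot(2n-1).
\]

Both end germs are outer.
By~\eqref{eqn:germ}, the direction~$u_m$ is the initial tangent rotated to the left by $\pi/2-\beta(m)$, and~$u_{m'}$ is the terminal tangent rotated to the left by $\pi/2+\beta(m')$.
Therefore $u_{m'}$ is obtained from~$u_m$ by a rotation through
\[
\varphi\coloneqq\beta(m)+\Theta+\beta(m')\in(0,4\ell\eta]\subset(0,\theta).
\]
On the other hand, two consecutive vertices of the arc lie on the same side or on two sides of one of the unfolded triangles.
So the angle between the lines spanned by~$u_m$ and~$u_{m'}$ is, modulo~$\pi$, a signed sum of at most~$n$ angles of triangles.
Hence $\varphi\in A$, contradicting the choice of~$\theta$.
\end{proof}

It remains to cut~$X$ into annuli and to push these towards the base point, as in Roe's argument for hyperbolic groups~\cite{Roe05}.

\begin{thm}
\label{thm:finite}
Let~$X$ be a $\CAT(0)$ triangle complex of bounded geometry.
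Then $\asdim(X)\le39$.
\end{thm}
\begin{proof}
Let~$r>0$.
We choose $v\ge1$ and $\nu\colon\IN\to\IN_{\ge1}$ such that, for all regular~$R$, the graph~$\Gamma$ has valence at most~$v$ and every ball of radius~$kr$ meets at most~$\nu(k)$ of its edges.
Let~$K$ be given by Theorem~\ref{thm:combination}.
Let~$T$ be given by Proposition~\ref{prop:tame} for $a\coloneqq Kr$.

We partition~$X$ into the annuli $Y_i\coloneqq b^{-1}\bigl([ir,(i+1)r)\bigr)$ with~$i\in\IN$, and define $\lambda\colon X\to X$ on each of them.
If $ir\le a+T+1$, we let~$\lambda$ be constant with value~$o$ on~$Y_i$.
Otherwise, we choose a regular value~$R$ between $ir-a-T-1$ and $ir-a-T$.
For $y\in Y_i$ and $k\le K$, let $\tau(y,k)\subset\Gamma$ be the image under~$f$ of the closed ball of radius~$kr$ around~$y$.
By Proposition~\ref{prop:tame}, $\tau(y,K)$ is a tame subtree, and hence so is every~$\tau(y,k)$.
These trees are nested as required in Theorem~\ref{thm:combination}.
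Since~$f$ is $1$-Lipschitz, $\tau(y,k)$ meets at most~$\nu(k)$ edges and thus has diameter at most~$\nu(k)$.
We let $\lambda|_{Y_i}$ be the map provided by Theorem~\ref{thm:combination}.

The displacement of~$\lambda$ is at most $2a+T+r+1$ plus the maximal diameter of a simplex.
An $r$-small set meets at most two annuli, so~$\lambda$ has $r$-multiplicity at most~$40$.
The claim follows from Lemma~\ref{lem:basic}.
\end{proof}

\section{Reduction to the dimension of the complex}
We improve the bound in Theorem~\ref{thm:finite} to~$2$.
Up to homotopy, the map from the nerve of a cover to the nerve of a much coarser cover factors through~$X$.
Hence it can be pushed off the top-dimensional simplices, but we have to do so with metric control.
Following Dranishnikov~\cite[Section~3]{Dra09}, we achieve this by finding bounded integral primitives of the obstruction cocycles.
We obtain them by rounding real primitives; for related uses of rounding, see~\cite{CDMW18}.

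\begin{setup}
\label{setup:chains}
Let~$X$ be an unbounded $\CAT(0)$ triangle complex of bounded geometry, and let~$D$ be the maximal diameter of a simplex.
\begin{itemize}
\item Let~$V$ be the vertex set of~$X$ with the induced metric. Then $\asdim(V)=\asdim(X)$.
\item Let $C_k\coloneqq\IZ[V^{k+1}]$ with the usual boundary operator, and let $C^R_*$ be the subcomplex spanned by the tuples of diameter at most~$R$.
By ordering~$V$, we view the simplicial chain complex of~$X$ as a subcomplex of~$C_*$.
\item Cochains are functions on tuples, and $|\cdot|$ denotes their supremum norm. We write compositions by juxtaposition.
\item A homomorphism $C_k\to C_l$ is \emph{controlled} if for every~$R$ there is an~$L$ such that each tuple of diameter at most~$R$ is mapped to a chain of $\ell^1$-norm at most~$L$ in the $L$-neighbourhood of the tuple.
\end{itemize}
\end{setup}

We remain in this situation until the end of the proof of Proposition~\ref{prop:reduction}.

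\begin{lem}
\label{lem:psi}
There is a controlled chain map $\psi\colon C_*\to C_*$ with values in the simplicial chains of~$X$, and a controlled chain homotopy~$h$ with $\id-\psi=\partial h+h\partial$.
In particular, $\psi$ vanishes in degrees at least~$3$.
\end{lem}
\begin{proof}
Balls in~$X$ are contractible.
So a reduced simplicial cycle in a ball bounds in the union of the simplices that meet the ball.
For bounded radius and bounded $\ell^1$-norm, there are only finitely many combinatorial types of such a subcomplex together with a cycle.
Thus the filling can be chosen with bounded $\ell^1$-norm.
We set $\psi\coloneqq\id$ and $h\coloneqq0$ in degree~$0$.
Inductively, we let~$\psi\sigma$ be such a filling of~$\psi\partial\sigma$, and we let~$h\sigma$ be the cone from the first entry of~$\sigma$ over the cycle $\sigma-\psi\sigma-h\partial\sigma$.
\end{proof}

For every simplicial $2$-cochain~$t$ on~$X$, the cochain~$t\psi$ is a cocycle on~$C_*$.
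Modulo integral cocycles and coboundaries, it can be made small.

\begin{lem}
\label{lem:spread}
For every~$R>0$ there exists~$\rho>0$ with the following property.
For every finitely supported real simplicial $2$-cochain~$t$ on~$X$, there are an integral simplicial $2$-cochain~$k$ and a real cochain~$w$ on~$C_1^R$, both supported in the $\rho$-neighbourhood of~$\supp(t)$, such that
\[
\bigl|(t-k)\psi-\delta w\bigr|\le1\qquad\text{on } C_2^R.
\]
\end{lem}
\begin{proof}
Let~$M\in\IN_{\ge1}$; it will be chosen depending only on~$X$ and~$R$.
All tuples that contribute below lie within a distance of~$\supp(t)$ that is bounded in terms of~$R$ and~$M$.
We choose a vertex~$o$ so far away that $b\coloneqq d(o,\cdot)$ exceeds~$M$ on all of them.
For $x\in V$ and $0\le j<M$, let $\phi_j(x)$ be a vertex nearest to the point of~$[x,o]$ at distance $\min\{j,b(x)\}$ from~$x$.
Since projections onto balls are $1$-Lipschitz, we have
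\[
d\bigl(\phi_j(x),\phi_j(y)\bigr)\le2d(x,y)+2D.
\]
Moreover, $d(x,\phi_j(x))\le M+D$, and $|b(\phi_j(x))-b(x)+j|\le D$ if $b(x)\ge M$.
The induced chain map~$\phi_j$ is homotopic to the identity by the prism operator, which is controlled with constants depending only on~$M$.
For a cocycle~$z$, the differences $z-z\phi_j$ and $z-z\psi$ are therefore coboundaries of compositions of~$z$ with controlled maps.
We write~$\sim$ for equality up to linear combinations of such coboundaries.

Write $t=\sum_it_i$, where~$t_i$ is supported on the triangles whose first vertex~$x$ satisfies $\lfloor b(x)\rfloor=i$.
Let $j(i)\in\{0,\dots,M-1\}$ be such that $i+j(i)\in M\IZ$.
Let~$t'$ be the restriction of the cocycle $\sum_it_i\psi\phi_{j(i)}$ to the triangles of~$X$.
Then $t\psi\sim t'\psi$.
The maps~$\phi_j$ send triangles to tuples of diameter at most~$4D$, and~$\psi$ is controlled.
Hence, on the support of~$t'$, the function~$b$ is within a constant~$c_1$ of~$M\IZ$, where~$c_1$ is independent of~$M$.

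We set $k\coloneqq\lfloor t'\rfloor$ and
\[
s\coloneqq\frac1M\sum_{j=0}^{M-1}(t'-k)\psi\phi_j\sim(t-k)\psi.
\]
Let~$\sigma$ be a tuple in~$C_2^R$ with first entry~$x$.
The tuples~$\phi_j\sigma$ have diameter at most $2R+2D$.
Also, $|t'-k|\le1$ and $\supp(t'-k)\subset\supp(t')$.
Thus there are constants $c_2,c_3$, depending only on~$X$ and~$R$, such that the $j$-th summand is bounded by~$c_2$ at~$\sigma$, and vanishes at~$\sigma$ unless $b(x)-j$ is within~$c_3$ of~$M\IZ$.
It follows that $|s(\sigma)|\le c_2(2c_3+1)/M$.
We choose~$M$ such that this is at most~$1$.

The above homotopies give a cochain~$w$ with $(t-k)\psi-s=\delta w$.
Since they are controlled, $k$ and~$w|_{C_1^R}$ are supported within a distance of~$\supp(t)$ that depends only on~$X$ and~$R$.
\end{proof}

The point of the next lemma is that the bound on the primitive is independent of~$R$.

\begin{lem}
\label{lem:primitive}
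Let $n\ge3$ and~$R>0$.
There exist $\rho\ge R$ and $\varepsilon>0$ with the following property.
Let~$c$ be an integral $n$-cocycle on~$C^\rho_*$ and let~$u$ be a finitely supported real cochain on~$C^\rho_{n-1}$ with
\[
|u|\le n\qquad\text{and}\qquad|c-\delta u|\le\varepsilon.
\]
Then there is an integral cochain~$g$ on~$C^R_{n-1}$ with $\delta g=c$ on~$C_n^R$ and $|g|\le2n+2$.
Moreover, $g(\sigma)=0$ if~$c$ and~$u$ vanish on all tuples in the $\rho$-neighbourhood of~$\sigma$.
\end{lem}
\begin{proof}
We choose $\rho\ge\max\{R,D\}$ such that $h$ and~$\psi$ map each tuple~$\sigma$ in~$C^R_{\le n}$ to a chain of~$C_*^\rho$ in the $\rho$-neighbourhood of~$\sigma$.
We choose~$\varepsilon$ such that these chains have $\ell^1$-norm at most~$1/\varepsilon$.
Since $\psi$ vanishes in degree~$n$, we have $\delta(ch)=c$ on~$C^R_n$.
On~$C^R_{n-1}$, we have
\[
ch=(c-\delta u)h+u\partial h=(c-\delta u)h+u-u\psi-\delta(uh).
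\]
We can write $u\psi=z+\delta w+s$ on~$C_{n-1}^R$, where~$z$ is an integral cocycle and $|s|\le1$.
Indeed, for $n\ge4$ we have $u\psi=0$ and take all three terms to be zero.
For~$n=3$, we apply Lemma~\ref{lem:spread} to the restriction of~$u$ to the triangles of~$X$ and set $z\coloneqq k\psi$.
We define
\[
g\coloneqq ch+z+\delta\lfloor uh+w\rfloor=(c-\delta u)h+u-s-\delta\{uh+w\},
\]
where $\{\cdot\}$ is the fractional part.
The first expression shows that~$g$ is an integral primitive of~$c$.
The second one shows that $|g|\le1+n+1+n$.
The claim on supports holds once~$\rho$ is also large compared with the constant of Lemma~\ref{lem:spread}.
\end{proof}

We recall the usual maps to nerves~\cite{BD08}.
For a set~$\calU$, let $\Prob(\calU)$ be the space of finitely supported probability measures on~$\calU$ with the $\ell^1$-metric.

\begin{lem}
\label{lem:nerve}
Suppose that $\asdim(V)\le n$ and let $\varepsilon,s>0$.
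Then there are a partition~$\calU$ of~$V$, an $\varepsilon$-Lipschitz map $p\colon V\to\Prob(\calU)$, and a constant~$D_p$ satisfying the following:
\begin{enumerate}
\item The member of~$\calU$ containing~$x$ belongs to $\supp p(x)$, and all members of $\supp p(x)$ lie in the ball of radius~$D_p$ around~$x$;
\item For every $s$-small set~$E$, the set $\bigcup_{x\in E}\supp p(x)$ has at most $n+1$ elements.
\end{enumerate}
\end{lem}
\begin{proof}
Let $L\coloneqq4(n+1)/\varepsilon$.
We choose a uniformly bounded partition~$\calU$ such that each $(s+2L)$-small set meets at most $n+1$ members.
The vector $(\max\{0,L-d(x,U)\})_{U\in\calU}$ has norm at least~$L$ and is $2(n+1)$-Lipschitz in~$x$.
We let~$p(x)$ be its normalisation.
\end{proof}

\begin{prop}
\label{prop:reduction}
Let $n\ge3$.
If $\asdim(V)\le n$, then $\asdim(V)\le n-1$.
\end{prop}
\begin{proof}
\emph{Model maps.}
For every map $\alpha\colon\{0,\dots,n-1\}\to\{0,\dots,n\}$, let $\alpha_0\colon\Delta^{n-1}\to\partial\Delta^n$ be its affine extension.
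For every integer~$k$ with $0<|k|\le2n+2$, we fix a continuous map $\alpha_k\colon\Delta^{n-1}\to\partial\Delta^n$ that agrees with~$\alpha_0$ on the boundary and for which the cycle $\alpha_k-\alpha_0$ represents $k\cdot[\partial\Delta^n]$.

Given a self-map~$\alpha$ of $\{0,\dots,n\}$ and integers $k_0,\dots,k_n$ of absolute value at most $2n+2$, the corresponding maps on the faces of~$\Delta^n$ form a self-map of~$\partial\Delta^n$.
Its degree is $\sgn(\alpha)+\sum_i(-1)^ik_i$, where $\sgn(\alpha)\coloneqq0$ if~$\alpha$ is not bijective.
Whenever the degree is zero, we fix an extension $\Delta^n\to\partial\Delta^n$.
We have chosen finitely many maps.
So there is $\theta\in(0,1/n)$, depending only on~$n$, such that all of them send points at $\ell^1$-distance at most~$\theta$ to points at distance less than~$1/n$.

\emph{The fine cover.}
Let~$r>0$.
We apply Lemma~\ref{lem:nerve} with the constants $\theta/r$ and~$r$ to obtain $p\colon V\to\Prob(\calU)$.
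Let~$P$ be the simplicial complex generated by the sets $\bigcup_{x\in E}\supp p(x)$ for $r$-small~$E$.
Then $\dim(P)\le n$.
We choose a point in every member of~$\calU$.
Using the order of~$V$, we regard the simplices of~$P$ as tuples of diameter at most $R\coloneqq r+2D_p$.

\emph{The coarse cover.}
Let $\rho$ and~$\varepsilon$ be given by Lemma~\ref{lem:primitive}.
We apply Lemma~\ref{lem:nerve} with the constants $\varepsilon/\rho$ and $R+2\rho$ to obtain $q\colon V\to\Prob(\calW)$, and we order~$\calW$.
Let $\pi(x)\in\Prob(\calW)$ be the Dirac measure at the member containing~$x$.
For a subset $J=\{W_0<\dots<W_n\}$ of~$\calW$, we set
\[
A_J(\mu_0,\dots,\mu_n)\coloneqq\det\bigl(\mu_i(W_j)\bigr)_{i,j}.
\]
The coboundary of~$A_J$ vanishes on every tuple of $n+2$ probability measures whose supports lie in a common set of at most $n+1$ elements.
Indeed, if this set is not~$J$, then all terms vanish.
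If it is~$J$, then the coboundary is the expansion of a determinant whose additional column $(1,\dots,1)$ is the sum of the other columns.

We define cochains on~$C_*^\rho$ by
\begin{align*}
c_J(x_0,\dots,x_n)&\coloneqq A_J\bigl(\pi(x_0),\dots,\pi(x_n)\bigr),\\
u_J(x_0,\dots,x_{n-1})&\coloneqq-\sum_{i=0}^{n-1}(-1)^iA_J\bigl(\pi(x_0),\dots,\pi(x_i),q(x_i),\dots,q(x_{n-1})\bigr).
\end{align*}
Then~$c_J$ is an integral cocycle, $u_J$ is finitely supported, and the prism identity gives
\[
(c_J-\delta u_J)(x_0,\dots,x_n)=A_J\bigl(q(x_0),\dots,q(x_n)\bigr).
\]
A determinant is bounded by the product of the $\ell^1$-norms of its rows.
Hence $|u_J|\le n$.
Subtracting one row from another also shows that $|c_J-\delta u_J|\le\varepsilon$.
Let~$g_J$ be the primitive of~$c_J$ from Lemma~\ref{lem:primitive}.

For a simplex~$\sigma$ of~$P$, let $J(\sigma)$ be the union of the sets $\supp q(x)$ over all~$x$ in the $\rho$-neighbourhood of~$\sigma$.
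This set has at most $n+1$ elements and contains~$J(\sigma')$ for every face~$\sigma'$ of~$\sigma$.
The cochains~$c_J$ and~$u_J$ vanish on a tuple $(x_i)_i$ unless $J\subset\bigcup_i\supp q(x_i)$.
Therefore, for every $(n-1)$-simplex~$\sigma$,
\begin{equation}
\label{eqn:local}
g_J(\sigma)=0\qquad\text{unless } J=J(\sigma).
\end{equation}

\emph{The compression.}
We define a continuous map $F\colon P\to\Prob(\calW)$ that sends each simplex~$\sigma$ into $\Prob(J(\sigma))$.
On simplices of dimension at most $n-2$, and on simplices with $|J(\sigma)|\le n$, let~$F$ be the affine extension of~$\pi$.
For any other simplex~$\sigma$, we set $J\coloneqq J(\sigma)$ and identify $\Prob(J)$ with~$\Delta^n$.
If $\dim(\sigma)=n-1$, we let $F|_\sigma$ be the model map~$\alpha_k$ with $\alpha=\pi|_\sigma$ and $k=-g_J(\sigma)$.
If $\dim(\sigma)=n$, then by~\eqref{eqn:local} the map $F|_{\partial\sigma}\colon\partial\sigma\to\partial\Delta^n$ has degree $c_J(\sigma)-g_J(\partial\sigma)=0$, and we use the fixed extension.
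By construction, every measure in the image of~$F$ is supported on at most $n$ elements.

For~$x\in V$, we choose $W(x)\in\calW$ of mass at least~$1/n$ in~$F(p(x))$.
Let~$\lambda(x)$ be a point of~$W(x)$ that depends only on~$W(x)$.
The displacement of~$\lambda$ is at most $D_p+\rho+D_q$.
Let~$E$ be $r$-small and let $x_*\in E$.
Then $p(E)$ lies in one simplex of~$P$ and has diameter at most~$\theta$.
So $F(p(x))$ is at distance less than~$1/n$ from $F(p(x_*))$ for all~$x\in E$, and thus $W(x)\in\supp F(p(x_*))$.
Hence~$\lambda$ has $r$-multiplicity at most~$n$, and Lemma~\ref{lem:basic} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Bounded spaces have asymptotic dimension zero.
If~$X$ is unbounded, we start from Theorem~\ref{thm:finite} and apply Proposition~\ref{prop:reduction} for $n=39,38,\dots,3$.
\end{proof}

\section{Group actions}
We deduce the statements on groups, beginning with geometric actions.

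\begin{proof}[Proof of Corollary~\ref{cor:groups}]
The complex has bounded geometry because the action is proper and cocompact.
By the \v Svarc--Milnor lemma and Theorem~\ref{thm:main}, we have $\asdim(G)\le2$.
The group~$G$ is finitely presented, and finitely presented groups of asymptotic dimension at most~$1$ are virtually free~\cite{FW07,Gen08}.
This proves~(i).
Finite asymptotic dimension implies property~A~\cite{HR00}, which implies exactness~\cite{Oza00} and coarse embeddability into a Hilbert space~\cite{Yu00}.
\end{proof}

For actions that are not proper, the stabilisers enter additively.

\begin{cor}
\label{cor:stabilisers}
Let~$G$ be a finitely generated group acting by simplicial isometries on a $\CAT(0)$ triangle complex~$X$ of bounded geometry.
Let~$G_x$ be the stabiliser of a vertex~$x$.
Then
\[
\asdim(G)\le\asdim(G_x)+2.
\]
\end{cor}
\begin{proof}
For every~$R$, the set $W_R\coloneqq\{g\in G\mid d(gx,x)\le R\}$ is a finite union of left cosets of~$G_x$.
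So $\asdim(W_R)=\asdim(G_x)$ by the finite union theorem~\cite{BD08}.
The Hurewicz theorem for group actions~\cite{BD06} states that $\asdim(G)\le\asdim(X)+\sup_R\asdim(W_R)$.
The claim now follows from Theorem~\ref{thm:main}.
\end{proof}

For example, Corollary~\ref{cor:stabilisers} applies to the fundamental group of a non-positively curved complex of finitely generated groups over a Euclidean polygon~\cite[Chapter~II.12]{BH99}, including a triangle, whenever the face group has finite index in all vertex groups.

\end{document}
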